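\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\newcommand\R{\mathbb R}
\newcommand\A{\mathbb A}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\m{\mathfrak m}
\newcommand\uu{\mathfrak u}
\newcommand\bb{\mathfrak b}
\newcommand\p{\mathfrak p}
\newcommand\aaa{\mathfrak a}
\newcommand\SSS{\mathcal S}
\newcommand\PP{\mathcal P}
\newcommand\ZZ{\mathcal Z}
\newcommand\per{\mathbb L}
\newcommand\bs{\backslash}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\As}{\operatorname{As}}
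\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pur}{\operatorname{pur}}

\title[Siegel cycles and the Asai $L$-function]{Siegel cycles on unitary Shimura varieties\\ and the pole of the Asai $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a CM extension. The Shimura variety of the quasi-split group $U(n,n)$ contains Hilbert--Siegel subvarieties of codimension $b=[F:\Q]\,n(n-1)/2$. Using the pole of the Asai $L$-function, we show that their classes span the residual cohomology of degree $2b$ attached to conjugate self-dual representations of $\GL_n(\A_E)$. For regular coefficient systems admitting a symplectic invariant, and levels which are maximal at the non-split primes, this proves the Hodge and Tate conjectures in the first degree where there is pure cohomology. In signature $(n,n-1)$, and for every coefficient system, we deduce that the generic cuspidal classes of middle degree which come from $U(n)\times U(n-1)$ with interlacing weights are algebraic. We also express the self-intersection of the cycles by a ratio of Asai $L$-values.
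\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be a CM field whose maximal totally real subfield $F$ has degree $d$. Let $\Pi$ be a cuspidal representation of $\GL_n(\A_E)$ which is conjugate self-dual and, up to a twist, cohomological. One of its two Asai $L$-functions has a pole at $s=1$. Grobner, Harris and Lapid \cite{GHL} identified the residue with the period of a cohomology class of top degree along the cycle defined by $\GL_n(F)$, under an archimedean hypothesis which was later proved by Sun \cite{Sun2}. That cycle has codimension
\[
b=d\,n(n-1)/2
\]
in a manifold which is not an algebraic variety. Tate's conjecture, on the other hand, asks for an \emph{algebraic} cycle behind a pole, as in the work of Harder, Langlands and Rapoport on Hilbert modular surfaces \cite{HLR}. The purpose of this paper is to produce such cycles for all $n$, and to derive new cases of the Hodge and Tate conjectures.

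The cycles live on the Shimura variety $\SSS$ of the quasi-split group $U(n,n)$, which has dimension $dn^2$. The subgroup $\Sp_{2n}$ defines a subvariety whose \emph{complex} codimension is the same number $b$. We call its Hecke translates \emph{Siegel cycles}. After a twist, and provided that its archimedean exponents are at least $2$ apart, $\Pi$ gives rise to a residual representation $J(\Pi)$ of $U(n,n)$, whose cohomology begins in degree $2b$. Our first result (Theorem \ref{thm:residual}) is that this lowest piece of cohomology is spanned by Siegel cycles. This holds for isobaric $\Pi$ as well, at every level, and it includes the case of constant coefficients.

For suitable coefficients and levels there is nothing else. Suppose that the coefficient system is regular among those which have an $\Sp_{2n}$-invariant vector, and that the level is the standard maximal one at the primes which do not split in $E$. Then there is no pure cohomology below degree $2b$, and \emph{all} of the pure cohomology in degree $2b$ is spanned by Siegel cycles. In particular, the Hodge and Tate conjectures hold for this cohomology group (Theorem \ref{thm:HT}).

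Restricting the Siegel cycles to the Shimura variety of $U(n,n-1)$, which has dimension $2b$, we reach tempered cuspidal classes in the middle degree. For every coefficient system, we prove that the classes of the generic cuspidal representations with base change $\Pi\boxplus\Pi'$ are algebraic, where $\Pi$ and $\Pi'$ have ranks $n$ and $n-1$ and interlacing exponents (Theorem \ref{thm:odd}). Finally, we show that the self-intersection of the $\Pi$-component of a Siegel cycle is
\[
L(2,\Pi,\As^+)\big/L(1,\Pi,\As^-)
\]
up to local factors (Theorem \ref{thm:norm}).

For $n=2$ and $F=\Q$ the cycles are divisors, and one recovers known results on Hermitian modular fourfolds and part of the theorem of Blasius and Rogawski on Picard modular surfaces \cite{BR}. In higher codimension, the main earlier results for unitary groups are those of Bergeron, Millson and M\oe glin \cite{BMM}. They concern low degrees, where the cohomology consists of theta lifts from smaller groups. Our classes lie in or near the middle degree, and for cuspidal $\Pi$ the parameter of $J(\Pi)$ contains no character at all. Theorem \ref{thm:odd} is analogous to Sweeting's result on Yoshida lifts for $\GL_2\times\operatorname{GSp}_4$ \cite{Sw}, where it is also the generic member of a packet that is reached by a special cycle. We do not prove algebraicity for the other members of the packets. This is the reason for the condition on the level in Theorem \ref{thm:HT}.

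The main point of the proof is that, near a zero-dimensional cusp, a Siegel cycle is a torus bundle over the cycle of \cite{GHL}. Its class can therefore be detected on the boundary. The reduction of a symplectic period of a residual representation to a Levi subgroup goes back to Jacquet and Rallis \cite{JR}. The local relation between $\Sp_{2n}$-distinction and $\GL_n(F)$-distinction is known, see \cite{DP} and \cite[Theorem 3]{MO}. Testing residual classes against compactly supported pseudo-Eisenstein forms is a device of Rohlfs and Speh \cite{RS}.

The connection with Tate's conjecture on poles is explained by Kottwitz's description of the Galois action \cite{Kot}, which we neither use nor prove. Take $F=\Q$ and let $\rho$ be the Galois representation of $\Pi$. The $J(\Pi)$-part of the intersection cohomology in degree $2b+2k$ should be a twist of $\wedge^k\rho\otimes\wedge^k\rho^\vee$. For $k=1$ its $L$-function over $\Q$ should be the Asai $L$-function. The pole is then accounted for by a hyperplane section of a Siegel cycle, and the complement realizes the hypothetical motive $M^\flat(\Pi)$ of \cite{GHL}.

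The construction of the algebraic classes (Proposition \ref{prop:exist}) does not use the endoscopic classification. From \S\ref{sec:HT} on we use Mok's results \cite{Mok}. For the inputs on which these originally depended, see \cite{AGIKMS,HD}.

\section{Notation and conventions}

\subsection{The groups}
We fix $n\ge2$ and a CM type of $E$, which identifies $E_v$ with $\C$ for each archimedean place $v$ of $F$. We write $\A$ and $\A_f$ for the adeles and finite adeles of $F$, and $\abs{\cdot}$ for the idele norm of $E$. Characters are viewed as characters of general linear groups through the determinant. Let $\varepsilon$ be the quadratic character of $E/F$, and let $\mu$ be a unitary Hecke character of $E$ extending it.

Give $E^{2n}$ the skew-Hermitian form for which the standard basis $e_1,\dots,e_n$, $f_1,\dots,f_n$ satisfies $\langle e_i,f_j\rangle=\delta_{ij}$ and $\langle e_i,e_j\rangle=\langle f_i,f_j\rangle=0$. Let $G$ be its unitary group over $F$. Conjugation of matrix entries is an involution $\sigma$ of $G$, with fixed group $H=\Sp_{2n}$. For a subgroup $L$ of $G$ we put $L_H=L\cap H$. The stabilizer $P$ of the span of the $e_i$ has Levi factor $\GL_n(E)$.

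Let $G_\infty=G(F\otimes\R)$ and $K_\infty=G_\infty\cap U(2n)^d$. Gothic letters denote complexified Lie algebras of the groups at infinity, and $\g=\mathfrak k\oplus\p$ is the Cartan decomposition. For finite $v$, the stabilizer $K_v^0$ of the standard lattice is a special maximal compact subgroup of $G(F_v)$. We put $K^0=\prod_vK^0_v$. Compact groups are given volume one.

\subsection{Coefficient systems}\label{sec:coeff}
A \emph{weight} of length $n$ is a family $x=(x_{v,i})$ of integers, for $v\mid\infty$ and $1\le i\le n$, with $x_{v,i}-x_{v,i+1}\ge2$. It is \emph{regular} if all these differences are at least $3$. Put $a_{v,i}=x_{v,i}-(n+1-2i)$. Let $V=V_x$ be the irreducible representation of $G_\infty$ with highest weight
\[
(a_{v,1},a_{v,1},a_{v,2},a_{v,2},\dots,a_{v,n},a_{v,n})
\]
at $v$. Its infinitesimal character at $v$ is $\{x_{v,i}\pm\frac12\}$. By the Cartan--Helgason theorem, the $V_x$ are exactly the irreducible algebraic representations with a non-zero $H$-invariant linear form. We fix such a form $\vartheta\in V^\vee$. The trivial representation corresponds to $x_{v,i}=n+1-2i$.

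\subsection{Residual representations}\label{sec:reps}
Let $\PP(x)$ be the set of isobaric representations $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ of $\GL_n(\A_E)$ such that each $\Pi_j$ is a conjugate self-dual cuspidal representation of some $\GL_{n_j}(\A_E)$, and such that $\Pi_v$ is induced from the characters $(z/\bar z)^{x_{v,i}}$ for every $v\mid\infty$. The $\Pi_j$ are distinct, and $\Pi_j\otimes\mu^{n_j-1}$ is cohomological and conjugate self-dual. Hence $\Pi$ is tempered at all places \cite{Ca}, and $L(s,\Pi_j,\As^+)$ has a pole at $s=1$ \cite[\S6.1]{GHL}.

Let $I(\Pi,s)$ be the normalized induction of $\Pi\abs{\cdot}^s$ from $P(\A)$ to $G(\A)$. The local components of $I(\Pi,\frac12)$ are standard modules. Its Langlands quotient $J(\Pi)$ is also the unique irreducible subrepresentation of $I(\Pi,-\frac12)$. The Eisenstein series induced from $\bigotimes_j\Pi_j\abs{\cdot}^{s_j}$ has a non-zero square-integrable multi-residue at $s_1=\dots=s_r=\frac12$ \cite[Theorem 2.1]{GRS}. This realizes $J(\Pi)$ in the discrete spectrum.

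Let $A_x$ be the representation of $G_\infty$ which at each place is the module $A_{\mathfrak q}(\lambda)$ with Levi subgroup $U(1,1)^n$ and with the infinitesimal character of $V$. By \cite[Theorems 5.5 and 6.16]{VZ} we have $J(\Pi)_\infty\cong A_x$, and
\begin{equation}\label{eq:poincare}
\sum_q\dim H^q(\g,K_\infty,A_x\otimes V^\vee)\,T^q=T^{2b}(1+T^2)^{dn}.
\end{equation}

\subsection{Shimura varieties and pure cohomology}\label{sec:pure}
Let $X=G_\infty/K_\infty$. For a neat compact open subgroup $K\subset G(\A_f)$, the quotient
\[
\SSS_K=G(F)\bs X\times G(\A_f)/K
\]
is a smooth quasi-projective variety of dimension $dn^2$. We use the same letter for a representation and its local system, and omit $K$ for the direct limit of cohomology groups over all levels.

On $\SSS_K$ there is an abelian scheme $\mathcal A$, well defined up to isogeny, whose rational homology is $E^{2n}$. Let $\mathcal H$ be its first rational cohomology sheaf. The system $V^\vee$ is a summand of some $\mathcal H^{\otimes m}\otimes\C$. The group $H^q(\SSS_K,\mathcal H^{\otimes m})$ is a summand of $H^{q+m}(\mathcal A^m,\Q)$, cut out by the action of multiplication by integers on the $m$ factors. A class in $H^q(\SSS_K,V^\vee)$ is called \emph{algebraic} if it is a complex linear combination of classes of algebraic cycles on $\mathcal A^m$. For constant coefficients one takes $m=0$. Changes of level and the action of $G(\A_f)$ preserve algebraic classes, since they are induced by finite maps and isogenies.

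We denote by $H^q_{\pur}(\SSS,V^\vee)$ the image of the map
\begin{equation}\label{eq:pure}
\bigoplus_{\pi\subset L^2_{\rm disc}(G(F)\bs G(\A))}H^q(\g,K_\infty,\pi\otimes V^\vee)\longrightarrow H^q(\SSS,V^\vee).
\end{equation}
It is a semisimple $G(\A_f)$-module. The source of \eqref{eq:pure} is the $L^2$-cohomology \cite{BC}, and hence the intersection cohomology of the minimal compactification \cite{Lo,SS}. Its image is therefore the lowest step of the weight filtration \cite{PS}. In particular, $H^q_{\pur}$ contains all algebraic classes, all Hodge classes and all Tate classes. The same applies to the smaller unitary group of \S\ref{sec:odd}.

\section{The Siegel cycles}

Let $X_H\subset X$ be the symmetric space of $H_\infty$, a product of $d$ Siegel half spaces. The natural morphism
\[
\SSS^H_K=H(F)\bs X_H\times H(\A_f)/K_H\longrightarrow\SSS_K
\]
is finite, and its image has codimension $b$. The form $\vartheta$ is a global section of $V^\vee$ over $\SSS_K^H$. Let
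\[
z_K\in H^{2b}(\SSS_K,V^\vee)
\]
be its image under the Gysin map. We denote by $\ZZ$ the $G(\A_f)$-submodule of $H^{2b}(\SSS,V^\vee)$ generated by all the $z_K$.

\begin{prop}\label{prop:alg}
The elements of $\ZZ$ are algebraic. In particular, $\ZZ$ is contained in $H^{2b}_{\pur}(\SSS,V^\vee)$ and is semisimple.
\end{prop}

\begin{proof}
By Weyl's first fundamental theorem for symplectic groups, the $H$-invariants in $\mathcal H^{\otimes m}\otimes\C$ are spanned by products of invariants of degree two. The rational invariants of degree two form the algebra $\operatorname{End}_H(E^{2n})=M_2(F)$. This algebra commutes with the complex structures parametrized by $X_H$. It therefore acts on $\mathcal A$ over $\SSS^H_K$ up to isogeny, and its elements give divisor classes on $\mathcal A^2$ over $\SSS_K^H$. Thus $\vartheta$ is a polynomial in divisor classes on the restriction of $\mathcal A^m$ to $\SSS_K^H$. Its push-forward is $z_K$.
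\end{proof}

\section{The boundary of a Siegel cycle}\label{sec:boundary}

Fix $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r\in\PP(x)$. Divide $\{1,\dots,n\}$ into consecutive blocks of sizes $n_1,\dots,n_r$. Let $Q=MU\subset P$ be the stabilizer of the corresponding flag $\mathcal F$ in the span of the $e_i$. Then $M=\prod_j\GL_{n_j}(E)$, and $Q_H=M_HU_H$ is a parabolic subgroup of $H$ with $M_H=\prod_j\GL_{n_j}(F)$. Let $A\cong\R_+^r$ be the group of positive scalars in the factors of $M_\infty$. Consider the cuspidal representation
\[
\tau=\delta_Q^{1/2}\otimes\bigotimes_j\Pi_j^\vee\abs{\cdot}^{1/2}
\]
of $M(\A)$. On the $j$-th factor, $\delta_Q^{1/2}=\abs{\cdot}^{m_j-n_j/2}$ with $m_j=n_j+\dots+n_r$. The restriction of $\delta_Q^{1/2}\abs{\cdot}^{1/2}$ to $M_H(\A)$ is $\delta_{Q_H}$.

\subsection{A Kostant component}
Let $N=\dim\uu_H$. Restriction to $\uu_H$, followed by $\vartheta$, is an $M_H$-equivariant map
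\[
\ell:\wedge^N\uu^*\otimes V\longrightarrow\wedge^N\uu_H^*\cong\C.
\]

\begin{lem}\label{lem:kostant}
There is an irreducible $M_\infty$-submodule $W\subset\wedge^N\uu^*\otimes V$, consisting of $\uu$-cocycles, such that $W^\vee$ has the infinitesimal character of $\tau_\infty$ and $\ell(W)\ne0$.
\end{lem}

\begin{proof}
We may work at one place $v$, so that $\g=\mathfrak{gl}_{2n}(\C)$ and $\h=\mathfrak{sp}_{2n}(\C)$. Renumber the $x_{v,i}$ as $\xi_1,\dots,\xi_n$ so that the exponents of $\Pi_{j,v}$ occupy the $j$-th block. Give $f_i$ the height $\xi_i+\frac12$ and $e_i$ the height $\xi_i-\frac12$. Let $\bb$ be the Borel subalgebra obtained by ordering the basis by decreasing height, and let $v_0\in V$ be a highest weight vector for $\bb$. Its weight plus $\rho_{\bb}$ is the height function.

The flag defining $\bb$ splits $\C^{2n}$ into $n$ orthogonal hyperbolic planes, each with a marked line. Hence $\dim(\bb\cap\h)=2n$, and counting dimensions gives $\bb+\h=\g$. So $v_0$ generates $V$ under $\h$, and $\vartheta(v_0)\ne0$.

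Let $\Phi$ be the set of roots in $\uu$ which are negative for $\bb$. Let $Y_\alpha^*$ be the basis of $\uu^*$ dual to a basis of root vectors $Y_\alpha$. By Kostant's theorem \cite{Kos}, the vector
\[
\kappa=\Big(\bigwedge_{\alpha\in\Phi}Y_\alpha^*\Big)\otimes v_0
\]
generates an irreducible $\m$-module $W$ of cocycles, whose infinitesimal character is the height function minus $\rho_{\uu}$. The diagonal torus $(\C^\times)^n$ acts on $e_i$ by $z_i$ and on $f_i$ by $\bar z_i^{-1}$. So this infinitesimal character is that of
\[
\delta_Q^{-1/2}\prod_iz_i^{\xi_i-1/2}\bar z_i^{-\xi_i-1/2}=\delta_Q^{-1/2}\prod_i(z_i/\bar z_i)^{\xi_i}(z_i\bar z_i)^{-1/2},
\]
which is dual to that of $\tau_v$.

It remains to see that $\abs\Phi=N$ and $\ell(\kappa)\ne0$. We denote weights of the torus by the names of the basis vectors. The involution $\sigma$ is the identity on the root spaces of the $e_i-f_i$. These roots have height $-1$, so they lie in $\Phi$. The other roots of $\uu$ are exchanged by $\sigma$ in pairs, of the form $\{e_i-f_j,\,e_j-f_i\}$ or $\{e_i-e_j,\,f_j-f_i\}$. The heights in a pair are $\pm(\xi_i-\xi_j)-1$ or $\pm(\xi_i-\xi_j)$, respectively. Since $\abs{\xi_i-\xi_j}\ge2$, exactly one root of each pair lies in $\Phi$. Therefore the $Y_\alpha^*$ with $\alpha\in\Phi$ restrict to a basis of $\uu_H^*$, and the lemma follows.
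\end{proof}

\subsection{The period on the Levi subgroup}
Put $K^M_\infty=K_\infty\cap M_\infty$ and $\SSS^M=M(F)\bs M(\A)/AK_\infty^M$. Let
\[
t=\sum_j\Big(\frac{d\,n_j(n_j+1)}2-1\Big),\qquad C=H^t(\m/\aaa,K_\infty^M,\tau\otimes W).
\]
Here $t$ is the top degree in which $\tau$ has cohomology, and $C\cong\tau_f$. Cusp forms are rapidly decreasing, so $C$ embeds in $H^t_c(\SSS^M,W)$ \cite{Bo}. The symmetric space of $M_{H,\infty}/A$ also has dimension $t$. Let $\Lambda$ generate the top exterior power of its tangent space. For a class in $C$, represented by a cuspidal form $\omega$, put
\[
\per(\omega)=\int_{M_H(F)\bs M_H(\A)^1}\ell\big(\omega(\Lambda)(h)\big)\,dh.
\]
This is the integral of $\omega$ along the cycle defined by $M_H$, so it can also be computed with a compactly supported representative. It transforms under $M_H(\A_f)$ by $\delta_{Q_H}$.

We now use the following result, which is \cite[\S6.2]{GHL} combined with Sun's proof \cite{Sun2} of the hypothesis made there. \emph{Let $\Pi_0$ be a conjugate self-dual cuspidal representation of $\GL_k(\A_E)$, cohomological with respect to $W_0$. Restrict its classes of top degree to the locally symmetric space of $\GL_k(F)$, apply the $\GL_k(F)$-invariant linear form on $W_0$, and integrate against $\varepsilon^{k-1}$. The resulting functional is non-zero.}

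\begin{prop}\label{prop:levi}
The functional $\per$ is non-zero on $C$.
\end{prop}

\begin{proof}
The $j$-th factor of $\tau$ is $(\Pi_j^\vee\otimes\mu^{n_j-1})\otimes\chi_j$, where
\[
\chi_j=(\mu\abs{\cdot}^{1/2})^{1-n_j}\abs{\cdot}^{m_j}.
\]
This is an algebraic Hecke character, equal to $\varepsilon^{n_j-1}$ on the ideles of $F$ of norm one. By Lemma \ref{lem:kostant}, the $j$-th factor of $W$ is the coefficient system of $\Pi_j^\vee\otimes\mu^{n_j-1}$, twisted by $\chi_{j,\infty}^{-1}$. By Schur's lemma, $W$ has up to scalars at most one linear form invariant under the derived group of $M_H$. So $\ell|_W$ is a non-zero multiple of the product of the invariant forms. After multiplying automorphic forms by the $\chi_j$, the functional $\per$ thus becomes a non-zero multiple of the product of the $r$ functionals just recalled.
\end{proof}

\subsection{Classes supported near the cusp}
Consider the covering
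\[
p:\SSS^Q_K=Q(F)\bs X\times G(\A_f)/K\longrightarrow\SSS_K.
\]
The part of $\SSS_K^Q$ defined by $Q(\A_f)K$ is a bundle of compact nilmanifolds over a finite level of $A\times\SSS^M$. Let $\omega$ be a closed compactly supported $W$-valued form of degree $t$ on $\SSS^M$. Multiply it by a compactly supported volume form of integral one on $A$, and pull it back to this bundle. Through the inclusion $W\subset\wedge^N\uu^*\otimes V$ we obtain a compactly supported $V$-valued form, of degree
\[
t+r+N=\dim_\R X_H=2dn^2-2b.
\]
It is closed because $W$ consists of cocycles. Its class depends only on the class of $\omega$, and the construction is $Q(\A_f)$-equivariant. The unnormalized induction of $C$ to $G(\A_f)$ is $I(\Pi^\vee,\frac12)_f$. Inducing, and pushing forward along $p$, we get a $G(\A_f)$-equivariant map
\[
\Theta:I(\Pi^\vee,\tfrac12)_f\longrightarrow H_c^{2dn^2-2b}(\SSS,V).
\]

\begin{prop}\label{prop:unfold}
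There is a constant $c\ne0$, depending only on the choice of measures and of $\Lambda$, such that for every neat $K\subset K^0$ and every $K$-invariant $\phi\in I(\Pi^\vee,\frac12)_f$,
\[
\int_{\SSS_K}z_K\cup\Theta(\phi)=c\,[K^0_H:K_H]\int_{K^0_H}\per(\phi(k))\,dk.
\]
\end{prop}

\begin{proof}
Write $\Theta(\phi)=p_*\beta$, with $\beta$ a form constructed as above. The left-hand side is the integral of $\vartheta(p_*\beta)$ over $\SSS_K^H$. It unfolds to a sum, over $\gamma\in Q(F)\bs G(F)/H(F)$, of integrals of $\beta$ over the translates by $\gamma$ of $X_H\times H(\A_f)$.

We may translate the volume form on $A$ by any $a=(a_1,\dots,a_r)\in A$ without changing $\Theta(\phi)$. Let $T(a)$ be the minimum of $a_1/a_2,\dots,a_{r-1}/a_r$ and $a_r$. The quotient $U(F)\bs U(\A)$ is compact, and conjugation by $a^{-1}$ does not expand $U$ when $T(a)\ge1$. Hence there is a compact set $\Omega\subset G(\A)$, independent of $a$, such that the translated form is supported in the image of $Q(F)a\Omega$.

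We claim that for $T(a)$ large only the trivial double coset contributes. Suppose that $\gamma h=ag$ with $\gamma\in G(F)$, $h\in H(\A)$ and $g\in\Omega$. As $\sigma$ fixes $h$ and $a$, we have
\[
\gamma\,\sigma(\gamma)^{-1}=a\,g\,\sigma(g)^{-1}a^{-1}.
\]
Consider the entries of this matrix below the block diagonal of $Q$. They are elements of $E$ which lie in a fixed fractional ideal and are $O(T(a)^{-1})$ at every archimedean place. So they vanish for $T(a)$ large, and $\gamma\sigma(\gamma)^{-1}\in Q(F)$. It follows that the flag $\gamma^{-1}\mathcal F$ is stable under $\sigma$. It therefore descends to an isotropic flag in the symplectic space $F^{2n}$. By Witt's theorem it is an $H(F)$-translate of $\mathcal F$. Thus $\gamma\in Q(F)H(F)$, as claimed.

We are left with the integral of $\vartheta(\beta)$ over $Q_H(F)\bs X_H\times H(\A_f)/K_H$. Use the decomposition $H(\A_f)=Q_H(\A_f)K_H^0$. Integration over $U_H(F)\bs U_H(\A)$ applies $\ell$ to the values of the form, and integration over $A$ contributes the factor one. The remaining integral over $M_H(F)\bs M_H(\A)^1$ is $\per$.
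\end{proof}

\begin{prop}\label{prop:exist}
The module $\ZZ$ contains a submodule isomorphic to $J(\Pi)_f$ which pairs non-trivially with the image of $\Theta$.
\end{prop}

\begin{proof}
The space $Q_H(\A_f)\bs H(\A_f)$ is closed in $Q(\A_f)\bs G(\A_f)$. Hence every smooth section of the induction of $C$ to $H(\A_f)$ extends to an element of $I(\Pi^\vee,\frac12)_f$. By Proposition \ref{prop:levi}, the right-hand side in Proposition \ref{prop:unfold} is therefore non-zero for some $K$ and $\phi$. So the transpose of $\Theta$ under Poincar\'e duality gives a non-zero equivariant map
\begin{equation}\label{eq:transpose}
\ZZ\longrightarrow I(\Pi,-\tfrac12)_f.
\end{equation}
The source is semisimple by Proposition \ref{prop:alg}, and the only irreducible submodule of the target is $J(\Pi)_f$.
\end{proof}

\section{The Hodge and Tate conjectures in degree $2b$}\label{sec:HT}

\subsection{Arthur parameters}
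By \cite[Theorem 2.5.2]{Mok}, every discrete automorphic representation $\pi$ of $G(\A)$ has a parameter $\psi=\boxplus_j\Pi_j[b_j]$. Here the $\Pi_j$ are conjugate self-dual and cuspidal, $[b_j]$ is the representation of $\operatorname{SL}_2$ of dimension $b_j$, and each $\pi_v$ lies in the packet of $\psi_v$. The parameter is determined by $\pi_f$. The local packets are multiplicity free, by \cite{Moe2} at the finite places and by \cite{AMR} at infinity when $\pi$ is cohomological. So a cohomological $\pi$ occurs only once in the discrete spectrum. The parameter of $J(\Pi)$ is $\Pi[2]=\boxplus_j\Pi_j[2]$.

\begin{lem}\label{lem:param}
Let $\pi$ be discrete, with parameter $\psi$, and suppose that $H^q(\g,K_\infty,\pi\otimes V^\vee)\ne0$ for some $q\le2b$. Then $\pi_\infty\cong A_x$ if and only if $\psi=\Pi[2]$ for some $\Pi\in\PP(x)$. If $x$ is regular, then these conditions hold and $q=2b$.
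\end{lem}

\begin{proof}
Let $v\mid\infty$. The $\Pi_j$ are regular algebraic up to a twist, hence tempered at $v$. So $\psi_v$ divides the set $\{x_{v,i}\pm\frac12\}$ into strings of consecutive elements, whose lengths are the $b_j$ and whose centres are the exponents of the $\Pi_{j,v}$. By \cite{AMR}, $\pi_v$ is a module $A_{\mathfrak q}(\lambda)$ with Levi subgroup $\prod_kU(p_k,q_k)$, where the $p_k+q_k$ are the lengths of the strings. Its Poincar\'e polynomial is \cite{VZ}
\[
T^{\,n^2-\sum_kp_kq_k}\prod_k\binom{p_k+q_k}{p_k}_{T^2}.
\]

Suppose that all strings have length at most $2$, as is the case if $x$ is regular or if $\psi=\Pi[2]$. Then $\sum p_kq_k\le n$, with equality only for $U(1,1)^n$. Since $q\le d(n^2-n)$, equality holds at every $v$. Thus $q=2b$ and $\pi_\infty\cong A_x$.

Conversely, let $\pi_\infty\cong A_x$. If $p_kq_k\ne0$, the $k$-th Gaussian binomial coefficient vanishes when $T^2$ is a primitive root of unity of order $p_k+q_k$. Their product is $(1+T^2)^n$. Hence there are $n$ factors $U(1,1)$, and all $b_j$ equal $2$. The centres of the strings are then the $x_{v,i}$, so $\boxplus_j\Pi_j\in\PP(x)$.
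\end{proof}

\subsection{Algebraicity of the residual classes}
Here is our first main theorem.

\begin{thm}\label{thm:residual}
Let $x$ be any weight and let $\Pi\in\PP(x)$. The natural map
\[
J(\Pi)_f\cong H^{2b}(\g,K_\infty,J(\Pi)\otimes V^\vee)\longrightarrow H^{2b}(\SSS,V^\vee)
\]
is injective. Its image is the whole $J(\Pi)_f$-isotypic part of $H^{2b}_{\pur}(\SSS,V^\vee)$, and it is contained in the span $\ZZ$ of the Siegel cycles. In particular, it consists of algebraic classes.
\end{thm}

\begin{proof}
A discrete $\pi$ with $\pi_f\cong J(\Pi)_f$ has parameter $\Pi[2]$. If it contributes to \eqref{eq:pure} in degree $2b$, then $\pi_\infty\cong A_x$ by Lemma \ref{lem:param}, so $\pi=J(\Pi)$. By \eqref{eq:poincare} and multiplicity one, the $J(\Pi)_f$-isotypic part of the source of \eqref{eq:pure} in degree $2b$ is therefore irreducible. Its image contains the non-zero submodule of $\ZZ$ found in Proposition \ref{prop:exist}. So it maps isomorphically onto that submodule.
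\end{proof}

\subsection{Spherical members of the local packets}
The next lemma is proved by M\oe glin's method of Jacquet modules \cite{Moe1}. We give the argument because $v$ may ramify in $E$.

\begin{lem}\label{lem:spherical}
Let $\Pi\in\PP(x)$, let $v$ be a finite place of $F$, and let $\pi_v$ lie in the packet of $\Pi_v[2]$. If $v$ splits in $E$, or if $\pi_v$ has a non-zero $K_v^0$-fixed vector, then $\pi_v\cong J(\Pi)_v$.
\end{lem}

\begin{proof}
At a split place the packet has one element. Suppose that $v$ does not split. The subgroups of relative rank one in $G(F_v)$ are $\operatorname{SL}_2(E_v)$ and $\operatorname{SL}_2(F_v)$, and $K_v^0$ meets them in their standard maximal compact subgroups. By the Gindikin--Karpelevich formula, the spherical vector of an unramified standard module therefore survives in the Langlands quotient. It follows that $\pi_v$ embeds in the principal series of an unramified character $\chi=(\abs{\cdot}^{s_1},\dots,\abs{\cdot}^{s_n})$ with $\Re s_1\le\dots\le\Re s_n\le0$. So $\chi$ occurs in the normalized Jacquet module of $\pi_v$.

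Let $\tilde\pi$ be the Langlands quotient of $\Pi_v\abs{\cdot}^{1/2}\times\Pi_v\abs{\cdot}^{-1/2}$ on $\GL_{2n}(E_v)$. Its twisted character is the transfer of a signed sum of the characters in the packet \cite[Theorem 3.2.1]{Mok}. All signs are $+1$, since the parameter sends $-1\in\operatorname{SL}_2$ to the centre of the dual group. Transfer commutes with Jacquet modules \cite[Appendix C]{Xu}, and there is no cancellation. Hence
\[
\tilde\chi=(\abs{\cdot}^{s_1},\dots,\abs{\cdot}^{s_n},\abs{\cdot}^{-s_n},\dots,\abs{\cdot}^{-s_1})
\]
occurs in the Jacquet module of $\tilde\pi$, and $\tilde\pi$ embeds in the principal series of $\tilde\chi$. As $\tilde\chi$ is antidominant, this principal series has a unique irreducible submodule, which is spherical. Thus $\Pi_v$ is unramified, and $J(\Pi)_v$ is the spherical subquotient of a principal series whose inducing character is a Weyl conjugate of $\chi$. It is therefore isomorphic to $\pi_v$.
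\end{proof}

\subsection{The full cohomology group}
Let $\mathcal V\subset\mathcal H^{\otimes m}$ be the rational local system whose complexification is the sum of the isotypic components of the $\Aut(\C)$-conjugates of $V^\vee$. We come to our second main theorem.

\begin{thm}\label{thm:HT}
Let $K=\prod_vK_v$ be neat, with $K_v=K_v^0$ at every finite place $v$ which does not split in $E$.
\begin{enumerate}
\item For any weight $x$, the square-integrable harmonic forms of degree $2b$ on $\SSS_K$ whose archimedean type is $A_x$ inject into $H^{2b}(\SSS_K,V^\vee)$, and their classes are algebraic.
\item If $x$ is regular, then $H^q_{\pur}(\SSS_K,V^\vee)=0$ for $q<2b$, and
\[
H^{2b}_{\pur}(\SSS_K,V^\vee)=\ZZ^K\cong\bigoplus_{\Pi\in\PP(x)}J(\Pi)_f^K.
\]
The Hodge conjecture, and the Tate conjecture at every prime, hold for the summand $H^{2b}(\SSS_K,\mathcal V)$ of $H^{2b+m}(\mathcal A^m,\Q)$.
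\end{enumerate}
\end{thm}

\begin{proof}
Let $\pi$ be discrete, with $\pi_\infty\cong A_x$ and $\pi_f^K\ne0$. By Lemmas \ref{lem:param} and \ref{lem:spherical}, $\pi=J(\Pi)$ for some $\Pi\in\PP(x)$. Different $\Pi$ give non-isomorphic $J(\Pi)_f$, so (1) follows from Theorem \ref{thm:residual}. If $x$ is regular, Lemma \ref{lem:param} shows that nothing else contributes to \eqref{eq:pure} at level $K$ in degrees $q\le2b$. This gives the first assertion of (2).

The conjugates of $V_x$ are again attached to regular weights. So the complexification of the lowest weight part of $H^{2b}(\SSS_K,\mathcal V)$ lies in the complex span of the cycle classes. Both subspaces are rational, so the lowest weight part itself lies in the rational span of the cycle classes. It contains every Hodge class and, after comparison with \'etale cohomology, every Tate class.
\end{proof}

\section{Cuspidal classes in signature $(n,n-1)$}\label{sec:odd}

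\subsection{Restriction of the Siegel cycles}
Let $G'\subset G$ be the stabilizer of the vector $e_n+\delta f_n$, where $\delta\in E^\times$ is purely imaginary. It is the quasi-split unitary group in $2n-1$ variables. Its Shimura variety $\SSS'$ has dimension $2b$.

Let $V'$ be \emph{any} irreducible algebraic representation of $G'_\infty$. Write its infinitesimal character at $v$ as
\[
x_{v,1}>y_{v,1}>x_{v,2}>\dots>y_{v,n-1}>x_{v,n}.
\]
Then $x$ and $y$ are weights, of lengths $n$ and $n-1$. The highest weight of $V'$ at $v$ has the form $(a_{v,1},c_{v,1},\dots,c_{v,n-1},a_{v,n})$, with the $a_{v,i}$ of \S\ref{sec:coeff}. By the branching law, $V'$ occurs exactly once in $V=V_x$. We obtain a map
\[
\operatorname{res}:H^{2b}(\SSS,V^\vee)\longrightarrow H^{2b}(\SSS',V'^\vee).
\]
It preserves algebraic classes, which on $\SSS'$ are defined using the restriction of $\mathcal A$. Indeed, pull-back between smooth varieties does so. The projection onto $V'^\vee$ commutes with $G'\times U(1)$, so by the first fundamental theorem for general linear groups it is given by a polynomial in divisor classes.

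\subsection{A Rankin--Selberg period}
Let $\Pi\in\PP(x)$ and let $\pi$ be a cuspidal representation of $G'(\A)$. Consider the pairing
\[
B_\pi(\varphi,\varphi')=\int_{G'(F)\bs G'(\A)}\varphi(g)\overline{\varphi'(g)}\,dg,\qquad\varphi\in J(\Pi),\ \varphi'\in\pi.
\]
Replace $\varphi$ by the Eisenstein series of \S\ref{sec:reps}. The result is the Rankin--Selberg integral for $U(2n-1)\times\GL_n$, see \cite[Chapter 3]{GRS} and \cite{MS}. It vanishes unless $\pi$ is globally generic. For generic $\pi$ it equals
\[
\frac{\prod_jL^\Sigma(s_j+\frac12,\pi^\vee\times\Pi_j)}
{\prod_jL^\Sigma(2s_j+1,\Pi_j,\As^+)\prod_{i<j}\prod_\pm L^\Sigma(s_i\pm s_j+1,\Pi_i\times\Pi_j^\vee)}
\]
times local integrals at the places of a finite set $\Sigma$. The local integrals can be made holomorphic and non-zero at any given point. At $s_1=\dots=s_r=\frac12$ the denominator is finite and non-zero. Taking the multi-residue gives the following.

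\begin{prop}\label{prop:RS}
If $\pi$ is not globally generic, then $B_\pi=0$. If $\pi$ is globally generic and every $\Pi_j$ is an isobaric summand of its base change, then $B_\pi\ne0$.\qed
\end{prop}

\subsection{An archimedean non-vanishing result}
Let $D$ be the generic discrete series representation of $G'_\infty$ with the infinitesimal character of $V'$. The cohomology groups of $A_x$ and $D$ in degree $2b$ are one-dimensional. They are generated by cocycles
\[
\eta:\wedge^{2b}\p\otimes V\longrightarrow A_x,\qquad\eta':\wedge^{2b}\p'\otimes V'\longrightarrow D.
\]
These are the orthogonal projections onto the minimal $K$-types $\Gamma$ and $\Gamma'$, each of which occurs once in the corresponding source \cite{VZ}. By \cite{SZ}, the space of continuous $G'_\infty$-invariant sesquilinear forms on the smooth vectors of $A_x\times D$ has dimension at most one.

\begin{lem}\label{lem:arch}
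Such a form $B_\infty\ne0$ exists, and $\sum_\xi B_\infty(\eta(\xi),\eta'(\xi))\ne0$, where $\xi$ runs over an orthonormal basis of $\wedge^{2b}\p'\otimes V'$.
\end{lem}

\begin{proof}
We work at one place, and drop it from the notation. Choose an orthogonal basis $p_1,q_1,\dots,p_n,q_n$ of $\C^{2n}$ such that the $p_i$ and the $q_i$ are orthonormal bases for the two factors of $K_\infty=U(n)\times U(n)$, and such that $G'$ is the stabilizer of $q_n$. The module $A_x$ is attached to the flag with successive blocks $\langle p_i,q_i\rangle$. The module $D$ is attached to the ordering $p_1,q_1,\dots,q_{n-1},p_n$.

We first show that $\eta$ is non-zero on $\Gamma'$. Write $Y(u,u')$ for the matrix unit taking $u'$ to $u$, and put
\[
w^-=\bigwedge_{i<j}Y(q_i,p_j),\qquad w^+=\bigwedge_{i<j}Y(p_i,q_j),\qquad w'^+=\bigwedge_{i\le j<n}Y(p_i,q_j).
\]
Then $\Gamma$ is generated by $w^+\wedge w^-\otimes v$ and $\Gamma'$ by $w'^+\wedge w^-\otimes v'$, where $v\in V$ and $v'\in V'$ are highest weight vectors. For $i<n$, let $u_i=p_1\wedge q_1\wedge\dots\wedge p_i\wedge q_i$, and let $u_i'$ be obtained from $u_i$ by replacing $q_i$ with $q_n$. Up to a power of the determinant, $V$ is the module generated by $v=\bigotimes_iu_i^{\otimes(a_i-a_{i+1})}$. The vector
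\[
\bigotimes_iu_i^{\otimes(c_i-a_{i+1})}\otimes u_i'^{\,\otimes(a_i-c_i)}
\]
is a highest weight vector for $G'$, with the highest weight of $V'$. We may take $v'$ to be its orthogonal projection to $V$, which the following computation shows to be non-zero. For $k\in K_\infty$, the inner product of $k(w^+\wedge w^-\otimes v)$ with $w'^+\wedge w^-\otimes v'$ is a power of $\det k$ times
\[
\langle kw^+,w'^+\rangle\,\langle kw^-,w^-\rangle\prod_{i<n}\langle ku_i,u_i\rangle^{c_i-a_{i+1}}\langle ku_i,u'_i\rangle^{a_i-c_i}.
\]
Each factor is non-zero for some permutation $k$ of the $q_j$. Take a cyclic shift for the first factor, the transposition of $q_i$ and $q_n$ for $\langle ku_i,u_i'\rangle$, and the identity for the others. The factors are real analytic and $K_\infty$ is connected, so the product does not vanish identically. Thus $\eta$ embeds $\Gamma'$ in $\Gamma$.

We construct $B_\infty$ by integrating matrix coefficients, following Harris and Li \cite{HL}. In the usual coordinates on the split tori, the half sums of the positive roots of $G$ and $G'$ are $(2n-1,2n-3,\dots,1)$ and $(2n-2,\dots,2)$. The Langlands exponent of $A_x$ is $(1,\dots,1)$. So on $G'_\infty$ the $K_\infty$-finite matrix coefficients of $A_x$ are bounded by the Harish-Chandra function of $G'_\infty$, up to logarithmic factors. Hence $A_x|_{G'_\infty}$ is tempered \cite{CHH}. The $K'_\infty$-finite matrix coefficients of $D$ are Schwartz functions. Consequently, for $\xi_0\in\eta(\Gamma')$ and $\xi_0'\in\Gamma'$, the integral
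\[
B_\infty(\xi,\xi')=\int_{G'_\infty}\langle g\xi,\xi_0\rangle\,\overline{\langle g\xi',\xi_0'\rangle}\,dg
\]
converges on finite vectors. By temperedness and Schur orthogonality, it extends to a bounded invariant form.

Identify $\eta(\Gamma')$ isometrically with $\Gamma'$. Let $\Psi(g),\Psi'(g)\in\operatorname{End}(\Gamma')$ be the compressions of $A_x(g)$ and $D(g)$ to these subspaces. By a theorem of Sun \cite{Sun1}, in an irreducible unitary representation with non-zero cohomology, the compression of $\exp Y$ to the minimal $K$-type is positive definite for every real $Y\in\p$. For $g=k\exp Y\in G'_\infty$ it follows that
\[
\tr\big(\Psi(g)\Psi'(g)^*\big)=\tr\big(\Psi(\exp Y)\Psi'(\exp Y)\big)>0.
\]
The integral of this function over $G'_\infty$ is a finite sum of values of the forms $B_\infty$ on $\eta(\Gamma')\times\Gamma'$. So one of these forms is non-zero there. For that form, Schur's lemma shows that $B_\infty(\eta(\cdot),\eta'(\cdot))$ is a non-zero multiple of the inner product of $\Gamma'$. The lemma follows.
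\end{proof}

\subsection{Algebraicity of the endoscopic classes}
Let $\Pi\in\PP(x)$ and $\Pi'\in\PP(y)$. The cuspidal summands of $\Pi\boxplus\Pi'$ are distinct, and for each of them the $L$-function of $\As^+$ has a pole at $s=1$. By automorphic descent \cite{GRS}, there is a globally generic cuspidal representation $\pi$ of $G'(\A)$ with base change $\Pi\boxplus\Pi'$. Its archimedean component is the generic member $D$ of a packet of discrete series. Our third main theorem concerns this representation.

\begin{thm}\label{thm:odd}
Let $V'$ be any irreducible algebraic representation of $G'_\infty$, with associated weights $x$ and $y$. Let $\pi$ be a globally generic cuspidal representation of $G'(\A)$ whose base change is $\Pi\boxplus\Pi'$, with $\Pi\in\PP(x)$ and $\Pi'\in\PP(y)$. Then the subspace
\[
\pi_f\cong H^{2b}(\g',K'_\infty,\pi\otimes V'^\vee)\subset H^{2b}(\SSS',V'^\vee)
\]
of the middle cohomology is contained in $\operatorname{res}(\ZZ)$. In particular, it consists of algebraic classes.
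\end{thm}

\begin{proof}
Let $\ZZ(\Pi)\subset\ZZ$ be the image of the map in Theorem \ref{thm:residual}. The $G'(\A_f)$-module $\operatorname{res}\ZZ(\Pi)$ consists of algebraic classes, so it lies in the semisimple module $H^{2b}_{\pur}(\SSS',V'^\vee)$. The $\pi_f$-isotypic part of the latter comes from the discrete representations $\pi'$ with $\pi'_f\cong\pi_f$. These have parameter $\Pi\boxplus\Pi'$ and occur with multiplicity one. They are discrete series at infinity, hence cuspidal \cite{Wa}.

Let $\omega$ be a harmonic form belonging to $J(\Pi)$. The component of the class of $\operatorname{res}\omega$ along $\pi'$ is determined by the inner products of $\operatorname{res}\omega$ with the harmonic cusp forms of $\pi'$. Indeed, $\operatorname{res}\omega$ is closed and of moderate growth, so these inner products depend only on its class \cite{Bo}. They are finite sums of values of $B_{\pi'}$.

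If $\pi'\ne\pi$, then $\pi'_\infty$ is not generic, and $B_{\pi'}=0$ by Proposition \ref{prop:RS}. The same proposition gives $B_\pi\ne0$. By archimedean uniqueness, $B_\pi=B_\infty\otimes B_f$ with $B_f\ne0$. The inner products for $\pi$ are the values of $B_f$ multiplied by the sum in Lemma \ref{lem:arch}, so they do not all vanish. Thus the $\pi_f$-isotypic part of $\operatorname{res}\ZZ(\Pi)$ is a non-zero submodule of $H^{2b}(\g',K'_\infty,\pi\otimes V'^\vee)$. This module is irreducible, so the two are equal.
\end{proof}

\section{A relation between the Siegel cycles and the Asai $L$-values}

\subsection{Local factors}
We return to $G$ and assume that $\Pi\in\PP(x)$ is cuspidal, so that $Q=P$. All $L$-functions are now products over the finite places. Realize $\Pi^\vee_v$ in its Whittaker model. Let $[\cdot,\cdot]_v$ and $\ell_v$ be the normalized invariant pairing and the normalized $\GL_n(F_v)$-invariant form of \cite[\S5.3, \S6.4]{GHL}, transported by the twist by $\mu^{n-1}$. Let $R_v$ be the standard intertwining operator on $I(\Pi^\vee,\frac12)_v$, multiplied by $L(2,\Pi_v,\As^+)/L(1,\Pi_v,\As^+)$. We identify its target with $I(\Pi^\vee,-\frac12)_v$ by a unitary isomorphism of the inducing representations. For $\phi\in I(\Pi^\vee,\frac12)_v$ put
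\[
\|\phi\|_v^2=\Big|\int_{K_v^0}\big[R_v\phi(k),\overline{\phi(k)}\,\big]_v\,dk\Big|,\qquad
\lambda_v(\phi)=\int_{K^0_{H,v}}\ell_v(\phi(k))\,dk.
\]
The first formula defines an invariant norm on the unitary quotient $J(\Pi^\vee)_v$. The proof below shows that $\lambda_v$ factors through this quotient. Let $\alpha_v(K_v)$ be the square of the norm of $\lambda_v$ on $J(\Pi^\vee)_v^{K_v}$. It equals $1$ for almost all $v$.

\subsection{The self-intersection formula}
By Theorem \ref{thm:residual}, the $J(\Pi)_f$-component of $z_K$ is represented by a unique square-integrable harmonic form $z_K(\Pi)$. This form is primitive, because it lies in the lowest degree. By the Hodge--Riemann relations, the square of its $L^2$-norm on $\SSS_K$ is, up to a constant, its Hermitian self-intersection against the $dn$-th power of the K\"ahler form.

\begin{thm}\label{thm:norm}
There is a constant $c(x)>0$, depending only on $E$, $n$, $x$ and the normalization of $\vartheta$ and of the metrics, such that for every cuspidal $\Pi\in\PP(x)$ and every neat $K=\prod_vK_v\subset K^0$,
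\[
\|z_K(\Pi)\|^2=c(x)\,\frac{[K_H^0:K_H]^2}{[K^0:K]}\cdot\frac{L(2,\Pi,\As^+)}{L(1,\Pi,\As^-)}\cdot\prod_{v<\infty}\alpha_v(K_v).
\]
\end{thm}

\begin{proof}
The representation $\Pi_\infty$ depends only on $x$. We fix the archimedean cocycles once and for all, using its Whittaker model. The symbol $\sim$ will mean equality up to a non-zero constant independent of $\Pi$ and $K$. By \cite[(5.2), (6.3)]{GHL}, the Petersson product and the period over $\GL_n(F)$ are, in this sense, $\Res_{s=1}L(s,\Pi\times\Pi^\vee)\prod_v[\cdot,\cdot]_v$ and $\Res_{s=1}L(s,\Pi,\As^+)\prod_v\ell_v$. Put
\[
\Delta=[K^0:K]\cdot\Res_{s=1}L(s,\Pi\times\Pi^\vee)\cdot\frac{\Res_{s=1}L(s,\Pi,\As^+)}{L(2,\Pi,\As^+)}.
\]

Let $\phi'\in I(\Pi^\vee,\frac12)_f^K$, and let $\omega$ be the harmonic form obtained from the residue of the Eisenstein series of $\overline{\phi'}\in I(\Pi,\frac12)_f^K$. The constant term of $\omega$ is given by the residue of the global intertwining operator. By the Gindikin--Karpelevich formula, the finite part of this residue is the normalized operator times the last factor of $\Delta$, up to a constant. Langlands' inner product formula for residues \cite{MW} gives
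\[
\|\omega\|^2\sim\Delta\,\|\phi'\|^2.
\]
Unfolding $\Theta(\phi)$ against the constant term of $\omega$ gives
\[
\Big|\int_{\SSS_K}\omega\wedge\Theta(\phi)\Big|\sim\Delta\,\abs{(\phi,\phi')},
\]
where $(\cdot,\cdot)$ is the inner product of $J(\Pi^\vee)_f$ defined by the local norms. The archimedean constant here is non-zero by Proposition \ref{prop:exist}. Hence the functional $\phi\mapsto\int\omega\wedge\Theta(\phi)$ factors through $J(\Pi^\vee)^K_f$, and the square of its norm is $\sim\Delta\|\omega\|^2$.

Take $\omega=z_K(\Pi)$. The other isotypic components of $z_K$ are killed by \eqref{eq:transpose}. By Proposition \ref{prop:unfold}, the functional is therefore
\[
\sim[K_H^0:K_H]\cdot\Res_{s=1}L(s,\Pi,\As^+)\cdot\prod_v\lambda_v.
\]
As $K$ is arbitrary and no $\lambda_v$ is zero, each $\lambda_v$ factors through $J(\Pi^\vee)_v$. Comparing the two expressions for the norm of the functional, we obtain
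\[
\Delta\,\|z_K(\Pi)\|^2\sim[K_H^0:K_H]^2\big(\Res_{s=1}L(s,\Pi,\As^+)\big)^2\prod_v\alpha_v(K_v).
\]
It remains to insert the factorization $L(s,\Pi\times\Pi^\vee)=L(s,\Pi,\As^+)L(s,\Pi,\As^-)$.
\end{proof}

\begin{rem}
The non-critical residue $\Res_{s=1}L(s,\Pi,\As^+)$, whose non-vanishing makes the class non-zero, has cancelled from the formula. The value $L(1,\Pi,\As^-)$ which remains is, after the twist by $\mu^{n-1}$, the one that governs the Whittaker rational structure in the bottom degree \cite[Theorem 7.1]{GHL}.
\end{rem}

\begin{thebibliography}{AGIKMS}

\bibitem[AMR]{AMR} N. Arancibia, C. M\oe glin and D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse Math. \textbf{27} (2018).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

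\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. M\oe glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. \textbf{216} (2016).

\bibitem[BR]{BR} D. Blasius and J. Rogawski, \emph{Tate classes and arithmetic quotients of the two-ball}, in: The zeta functions of Picard modular surfaces, CRM, Montr\'eal, 1992.

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. \textbf{14}, 1981.

\bibitem[BC]{BC} A. Borel and W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. \textbf{50} (1983).

\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

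\bibitem[DP]{DP} S. Dijols and D. Prasad, \emph{Symplectic models for unitary groups}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GHL]{GHL} H. Grobner, M. Harris and E. Lapid, \emph{Whittaker rational structures and special values of the Asai $L$-function}, Contemp. Math. \textbf{664} (2016).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[HLR]{HLR} G. Harder, R. P. Langlands and M. Rapoport, \emph{Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen}, J. Reine Angew. Math. \textbf{366} (1986).

\bibitem[HL]{HL} M. Harris and J.-S. Li, \emph{A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. \textbf{7} (1998).

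\bibitem[JR]{JR} H. Jacquet and S. Rallis, \emph{Symplectic periods}, J. Reine Angew. Math. \textbf{423} (1992).

\bibitem[Kos]{Kos} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961).

\bibitem[Kot]{Kot} R. Kottwitz, \emph{Shimura varieties and $\lambda$-adic representations}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Lo]{Lo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. \textbf{67} (1988).

\bibitem[MO]{MO} A. Mitra and O. Offen, \emph{On $\Sp$-distinguished representations of the quasi-split unitary groups}, J. Inst. Math. Jussieu \textbf{20} (2021).

\bibitem[M\oe1]{Moe1} C. M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory \textbf{19} (2009).

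\bibitem[M\oe2]{Moe2} C. M\oe glin, \emph{Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques}, in: On certain $L$-functions, Clay Math. Proc. \textbf{13}, 2011.

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015).

\bibitem[MS]{MS} K. Morimoto and D. Soudry, \emph{On $L$-functions for $U_{2n+1}\times\Res_{E/F}\GL_m$ $(m>n)$}, J. Number Theory \textbf{216} (2020).

\bibitem[PS]{PS} C. Peters and M. Saito, \emph{Lowest weights in cohomology of variations of Hodge structure}, Nagoya Math. J. \textbf{206} (2012).

\bibitem[RS]{RS} J. Rohlfs and B. Speh, \emph{Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes}, in: On certain $L$-functions, Clay Math. Proc. \textbf{13}, 2011.

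\bibitem[SS]{SS} L. Saper and M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. \textbf{132} (1990).

\bibitem[Sun1]{Sun1} B. Sun, \emph{Positivity of matrix coefficients of representations with real infinitesimal characters}, Israel J. Math. \textbf{170} (2009).

\bibitem[Sun2]{Sun2} B. Sun, \emph{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. \textbf{168} (2019).

\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. \textbf{175} (2012).

\bibitem[Sw]{Sw} N. Sweeting, \emph{Tate classes and endoscopy for $\operatorname{GSp}_4$ over totally real fields}, arXiv:2211.10838.

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984).

\bibitem[Wa]{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in: Operator algebras and group representations II, Pitman, 1984.

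\bibitem[Xu]{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\Sp(N)$ and $\operatorname{SO}(N)$}, Manuscripta Math. \textbf{154} (2017).

\end{thebibliography}

\end{document}
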